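\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hm}{\mathcal H}
\newcommand{\Bad}{\mathcal B}
\newcommand{\Sing}{\mathcal S}
\newcommand{\Cl}{\mathcal A}
\newcommand{\Err}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\title[Critical regularity for biharmonic maps]{Excess estimates and optimal regularity for stationary biharmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a stationary extrinsic biharmonic map $f$ from a domain in $\R^m$, $m\ge5$, into an arbitrary closed manifold satisfies an interior $L^{4/k}$ bound on $\nabla^kf$ for every $k\ge1$. The bound depends only on $k$, the dimension, the target and the energy. In particular, every stationary biharmonic map is locally in $W^{4,1}$. The exponent is optimal even for a single map: we construct a stationary biharmonic map that lies in no $W^{1,p}$ with $p>4$ and whose singular set has dimension $m-4$. We also derive the energy identity for arbitrary closed targets.
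\end{abstract}

\maketitle

\section{Introduction}

This paper determines the optimal interior integrability of the derivatives of a stationary biharmonic map $f\in W^{2,2}(\Omega,N)$, where $\Omega\subset\R^m$, $m\ge5$, and $N\subset\R^\ell$ is any smooth closed submanifold. We assume neither small energy nor any condition on $N$.

Partial regularity was established by Chang, L.~Wang and Yang \cite{CWY} for spheres and by C.~Wang \cite{Wang4,Wang} for general targets; see also \cite{LR,Struwe}. The singular set $\Sing(f)$ of a stationary map has zero $(m-4)$-dimensional measure. Adapting Lin's analysis of defect measures \cite{Lin}, Scheven \cite{Scheven} obtained $\dim\Sing(f)\le m-5$ for minimizers, and for stationary maps into special targets.

Breiner and Lamm \cite{BL} made these results quantitative with the method of Cheeger and Naber \cite{CN}. From a volume bound on the quantitative singular strata they deduced
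\begin{equation}\label{BLest}
\int_{B_1}\sum_{k=1}^4|\nabla^kf|^{p/k}\le C
\end{equation}
for all $p<5$ when $f$ is minimizing. For stationary maps they proved \eqref{BLest} for $p<6$, or in a larger range, under their \emph{Condition S}. In its weakest form this condition says that there is no nonconstant $0$-homogeneous biharmonic map in $C^\infty(\R^5\setminus\{0\},N)$. It fails, for instance, for every round sphere of dimension at least four. Guo, Jiang, Xiang and Zheng \cite{GJXZ} used the theory of Naber and Valtorta \cite{NV} to reach the weak-type endpoints of these estimates under the same hypotheses. For general targets, the small energy theorem gives only a weak-type bound at $p=4$, and it is asked in \cite{GJXZ} whether some $p>4$ is admissible.

The corresponding questions for harmonic maps were answered recently. Naber and Valtorta \cite{NVE} proved the energy identity, which Lin and Rivi\`ere \cite{LinR} had obtained for spheres. A uniform $W^{2,1}$ estimate was proved by Dai, H.~Wang and W.~Wang \cite{DWW} and by X.~Li \cite{Li}. Jiang, C.~Li and Yu \cite{JLY} constructed stationary harmonic maps whose singular set has codimension two.

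Our main result, Theorem \ref{main}, removes Condition S at the critical exponent and treats derivatives of every order. For every stationary biharmonic map $f:B_4\to N$ with $\int|\nabla^2f|^2\le\Lambda$,
\[
\int_{B_1\setminus\Sing(f)}|\nabla^kf|^{4/k}\le C(m,N,\Lambda,k)\qquad\text{for all }k\ge1,
\]
and $f\in W^{4,1}(B_1)$. No uniform estimate with $p>4$ holds for any target that violates Condition S (Remark \ref{sharp}). In Theorem \ref{example} we show that $p=4$ cannot be improved even for a single map. This answers the question of \cite{GJXZ} in the negative, and shows that the bound $\dim\Sing(f)\le m-5$ fails for general stationary maps.

As an application, Theorem \ref{identity} gives the energy identity for all $m\ge5$ and all $N$. For $m=4$ see \cite{LauR,LY,WZ}. We understand that Guo, C.~Wang and Xiang have treated round spheres in higher dimensions, and we claim no priority in that case. We add nothing for minimizers, where the estimate of \cite{GJXZ} is sharp. The target in our example is smooth, and we do not know whether such an example exists for a real analytic target.

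The estimates follow from Theorem \ref{carleson}, which says that every positive power of a height excess is summable over scales. Its proof is a compactness argument and needs no decomposition into annuli and bubbles. The key point is that, in a blow-up, a corrected variance of the energy about its center of mass is nonnegative and subharmonic. The two vector fields combined in \eqref{xi} have harmonic counterparts in \cite{DWW}, and a variance function also appears in \cite{Li}. The slicing argument for the energy identity goes back to \cite{Lin,LinR}. Our example follows the scheme of \cite{JLY}: one takes a bubble whose scale vanishes to infinite order, and absorbs a smooth error by changing the target.

\section{Background and Definitions}

Throughout, $n:=m-4\ge1$. A map $f\in W^{2,2}(\Omega,N)$ is \emph{weakly biharmonic} if it is critical for $\int|\Delta f|^2$ under the variations $\pi_N(f+tX)$, $X\in C_c^\infty(\Omega,\R^\ell)$, where $\pi_N$ is the nearest point projection. It is \emph{stationary} if it is also critical under the variations $f(x+t\xi(x))$, $\xi\in C^\infty_c(\Omega,\R^m)$. The set $\Sing(f)$ is the complement of the largest open set on which $f$ is smooth.

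For smooth maps the equation is $\Delta^2f\perp T_fN$. Differentiating the relation $\partial_jf\in T_fN$ three times puts it in the form
\begin{equation}\label{EL}
\Delta^2f=\sum B(f)(\nabla^{k_1}f,\dots,\nabla^{k_s}f),\qquad s\ge2,\quad k_j\ge1,\quad \textstyle\sum k_j=4,
\end{equation}
with smooth multilinear coefficients $B$.

Set $\mu_f=|\nabla^2f|^2dx$, $P_{jl}=\nabla\partial_jf\cdot\nabla\partial_lf$, $G_{jl}=\partial_jf\cdot\partial_lf$, and, summing over repeated indices,
\[
I(f,\xi):=|\nabla^2f|^2\dv\xi-4P_{jl}\partial_j\xi_l+G_{jl}\,(2\partial_j\Delta\xi_l-\partial_j\partial_l\dv\xi).
\]
The energies $\int|\Delta f|^2$ and $\int|\nabla^2f|^2$ have the same variations. We differentiate the second and use $2\partial_{jk}f\cdot\partial_lf=\partial_jG_{kl}+\partial_kG_{jl}-\partial_lG_{jk}$. This shows that criticality under domain variations is equivalent to
\begin{equation}\label{stress}
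\int I(f,\xi)=0\qquad\text{for all }\xi\in C_c^\infty(\Omega,\R^m).
\end{equation}
For any smooth $f$ with values in $\R^\ell$, the same computation gives
\begin{equation}\label{smoothstress}
\int I(f,\xi)=-2\int\xi_j\,\partial_jf\cdot\Delta^2f .
\end{equation}

We quote three facts about stationary maps. Put
\[
\theta(x,r)=r^{-n}\int_{B_r(x)}\big(|\nabla^2f|^2+r^{-2}|\nabla f|^2\big).
\]
First, there is $\eps_1(m,N)>0$ such that $\theta(x,r)\le\eps_1$ implies that $f$ is smooth in $B_{r/2}(x)$, with $r^k|\nabla^kf|\le C_k$ there. Consequently $\Hm^n(\Sing(f))=0$ \cite{Wang,Struwe,Scheven}.

Second, if $\Omega=B_4$ and $\int|\nabla^2f|^2\le\Lambda$, then by \cite[Lemma A.2]{Scheven} and interpolation (see also \cite[Section 2.1]{GJXZ}),
\begin{equation}\label{morrey}
\theta(x,r)\le\Lambda_0=\Lambda_0(m,N,\Lambda)\qquad\text{whenever }B_r(x)\subset B_3 .
\end{equation}

Third, let $X$ be the position vector relative to $x$ and let $\partial_Xf=X\cdot\nabla f$. The monotonicity formula \cite{CWY,Angelsberg} states that, for a.e.\ $s<r$, the quantity
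\[
r^{-n}\int_{B_r(x)}|\Delta f|^2+r^{3-m}\int_{\partial B_r(x)}\Big(\partial_X|\nabla f|^2+4|\nabla f|^2-4\frac{|\partial_Xf|^2}{r^2}\Big)
\]
increases from radius $s$ to radius $r$ by
\[
4\int_{B_r(x)\setminus B_s(x)}\Big(\frac{|\nabla\partial_Xf|^2}{|X|^{m-2}}+(m-2)\frac{|\partial_Xf|^2}{|X|^{m}}\Big).
\]
By \eqref{morrey}, its absolute value has bounded mean over each dyadic interval of radii. Fubini's theorem therefore gives, for $x\in B_2$,
\begin{equation}\label{pinch}
\int_0^{1/8}W(x,r)\frac{dr}r\le C,\qquad W(x,r):=r^{-m}\int_{B_r(x)}\big(r^2|\nabla\partial_Xf|^2+|\partial_Xf|^2\big).
\end{equation}

\begin{defn}
As in \cite{BL}, the \emph{regularity scale} $r_f(x)$ is the supremum of the $r$ such that $B_r(x)\subset\Omega$, $f\in C^4(B_r(x))$ and $\sum_{k=1}^4r^k|\nabla^kf|\le1$ on $B_r(x)$. It is $0$ if there is no such $r$. We write $\Bad_r(f)=\{r_f\le r\}$.
\end{defn}

The function $r_f$ is $1$-Lipschitz.

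\begin{lem}\label{reg}
Let $f$ be stationary.
\begin{enumerate}
\item If $0<r\le r_f(x)$, then $r^k|\nabla^kf|\le C_k\big(r^{2-m}\int_{B_r(x)}|\nabla f|^2\big)^{1/2}$ on $B_{r/2}(x)$ for all $k\ge1$.
\item There are $K\ge8$ and $\eps_0>0$, depending on $m$ and $N$, such that $B_{Kr}(x)\subset\Omega$ and $\mu_f(B_{Kr}(x))<\eps_0r^n$ imply $r_f(x)>r$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $r=1$. In (1), bootstrapping in \eqref{EL} bounds all derivatives of $f$ on $B_{3/4}(x)$. Then \eqref{EL} is a linear system for $f$ minus its mean, with controlled smooth coefficients. Interior estimates and the Poincar\'e inequality give the claim.

In (2), the Poincar\'e inequality and the boundedness of $N$ give a matrix $M$ with $|M|\le C/K$ and $\int_{B_K(x)}|\nabla f-M|^2\le CK^2\eps_0$. Hence $\theta(x,8)\le C(K^{-2}+K^2\eps_0)$. Choose $K$ large and then $\eps_0$ small, and apply the small energy theorem followed by (1).
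\end{proof}

We often use the following consequence. If $f_i$ are stationary and $\mu_{f_i}(U)\to0$ for an open set $U$, then on compact subsets of $U$, for large $i$,
\begin{equation}\label{linear}
|\nabla^kf_i|\le C_k\|\nabla f_i\|_{L^2(U)} .
\end{equation}
Also, Lemma \ref{reg}(2), Fubini's theorem and \eqref{morrey} give
\begin{equation}\label{volume}
\Vol(\Bad_r(f)\cap B_\rho(x))\le Cr^4\rho^n\qquad\text{for }x\in B_2,\quad r\le\rho\le1/(2K).
\end{equation}

\begin{defn}
The \emph{excess} of $f$ in $B_r(x)$ is
\[
H_f(x,r):=\inf_L\ r^{-n-2}\int_{B_r(x)}\big(\dist(\cdot,L)^2|\nabla^2f|^2+|\nabla f|^2\big),
\]
where $L$ ranges over the affine $n$-planes in $\R^m$.
\end{defn}

The excess is scale invariant, and $H_f\le\theta$.

\section{Excess Estimates}

\begin{thm}\label{carleson}
Let $f:B_4\to N$ be a stationary biharmonic map with $\int|\nabla^2f|^2\le\Lambda$. For every $p>0$,
\[
\int_0^1\Big(r^{-4}\int_{B_1\cap\Bad_r(f)}H_f(x,r)^p\,dx\Big)\frac{dr}r\le C(m,N,\Lambda,p).
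\]
\end{thm}

By \eqref{volume} the expression in parentheses is bounded, so the content of the theorem is the summability in $r$. We first use the monotonicity formula to dispose of the balls where the excess is not small. On the remaining balls we prove an alternative: either the excess decays, or it is much larger on average at some smaller scale. In both cases its contribution can be absorbed.

\begin{lem}[Quantitative Rigidity]\label{rigid}
For every $\delta>0$ there are $R\ge K+10$ and $\eta>0$, depending on $m,N,\Lambda_0,\delta$, with the following property. Let $f$ be stationary on a domain containing $B_{2R}$, with $\theta\le\Lambda_0$ on all balls in $B_{2R}$. If $r_f(0)\le1$ and $\int_{B_K}W(x,R)\,d\mu_f(x)\le\eta$, then $H_f(0,10)\le\delta$.
\end{lem}

\begin{proof}
Suppose that $f_i$ is a counterexample with $R=i$ and $\eta=i^{-m-1}$, and write $\mu_i=\mu_{f_i}$. By Lemma \ref{reg}, $\mu_i(B_K)\ge\eps_0$. So the points of $B_K$ with $W(x,i)\le2\eta/\eps_0$ form a set of measure at least $\eps_0/2$. The $t$-neighborhood of an affine subspace of dimension less than $n$ meets $B_K$ in measure at most $C\Lambda_0t$. For a fixed small $t$ we can therefore choose $n+1$ of these points, each at distance at least $t$ from the affine span of its predecessors.

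Pass to a subsequence so that these points converge to $x_0,\dots,x_n$, which span an $n$-plane $L$. Assume also that $\mu_i\rightharpoonup\mu$, and that $f_i\to f$ weakly in $W^{2,2}_{loc}(\R^m)$ and strongly in $W^{1,2}_{loc}$. Choose coordinates $(y,z)\in\R^n\times\R^4$ with $x_0=0$ and $L=\{z=0\}$, and let $X_j=x-x_j$.

We have $X_j\cdot\nabla f=0$ for every $j$, so $f$ is a $0$-homogeneous function of $z$ alone. The integral of $|\nabla^2f|^2$ diverges logarithmically at $L$ unless $\nabla^2f=0$. Thus $f$ is constant and $\nabla f_i\to0$ in $L^2_{loc}$. The bound on $W$ now gives $(\nabla^2f_i)X_j\to0$ in $L^2_{loc}$. Taking $\xi=\varphi X_j$ in \eqref{stress}, we obtain
\[
\int(X_j\cdot\nabla\varphi+n\varphi)\,d\mu=0\qquad\text{for all }\varphi\in C_c^\infty(\R^m).
\]
Subtracting these identities shows that $\mu$ is invariant under translations along $L$. The identity with $j=0$ then reduces to $\int z\cdot\nabla_z\varphi\,d\mu=0$, so $\mu$ is supported on $L$. Hence $H_{f_i}(0,10)\to0$, a contradiction.
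\end{proof}

From now on $(y,z)\in\R^n\times\R^4$, $L=\{z=0\}$ and $Q_t=B^n_t\times B^4_t$. The indices $a,b,c$ refer to $y$, and $\alpha,\beta$ refer to $z$. We identify measures on $L$ with measures on $\R^n$. Fix a radial cutoff $0\le\psi\le1$ with $\psi=1$ for $|z|\le1$ and $\supp\psi\subset B_2^4$. For $\varphi\in C_c^\infty(B^n_4)$ and $0<t\le1$ put
\begin{equation}\label{xi}
\xi_t=\psi(z/t)\Big(-\tfrac12|z|^2\nabla\varphi(y),\ \varphi(y)z\Big).
\end{equation}
On $\{|z|\le t\}$ the field $\xi=\xi_t$ satisfies
\begin{gather*}
\partial_a\xi_\alpha+\partial_\alpha\xi_a=0,\qquad\partial_\beta\xi_\alpha=\varphi\delta_{\alpha\beta},\qquad\partial_b\xi_a=-\tfrac12|z|^2\partial_{ab}\varphi,\\
\dv\xi=4\varphi-\tfrac12|z|^2\Delta\varphi,\qquad 2\partial_\beta\Delta\xi_\alpha-\partial_{\alpha\beta}\dv\xi=3\delta_{\alpha\beta}\Delta\varphi .
\end{gather*}
Hence, on this set and for any map $w$,
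\begin{equation}\label{core}
\begin{split}
I(w,\xi_t)={}&4\varphi|\nabla\nabla_yw|^2-\Delta\varphi\,\big(\tfrac12|z|^2|\nabla^2w|^2-3|\nabla w|^2\big)\\
&+O\big(|z|^2|\nabla\nabla_yw|^2+|\nabla w||\nabla_yw|\big).
\end{split}
\end{equation}

The next lemma gives the sign of the contribution of the neck region.

\begin{lem}\label{neck}
Let $v\in W^{1,2}(Q_4,\R^\ell)$ satisfy $\Delta^2v=0$ in $Q_4\setminus L$, and suppose that $|z|\nabla^2v$ and $\nabla\nabla_yv$ belong to $L^2(Q_4)$. If $\varphi\ge0$, then
\[
\int_{Q_4\setminus L}I(v,\xi_1)\ge0 .
\]
If equality holds, then $\Delta^2v=0$ in $\{\varphi>0\}\times B^4_4$.
\end{lem}

\begin{proof}
Let $J_t(w)=\int_{Q_4\setminus L}I(w,\xi_t)$. By \eqref{core}, the quadratic form $J_t$ satisfies $|J_t(w)|\le C\|w\|_t^2$ uniformly in $t$, where
\[
\|w\|_t^2=\int_{\supp\varphi\times B^4_{2t}}\big(|\nabla\nabla_yw|^2+t^{-2}|z|^2|\nabla^2w|^2+t^{-2}|\nabla w|^2\big).
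\]
By \eqref{smoothstress}, $J_t(v)$ does not depend on $t$.

The distribution $\Delta^2v$ is supported on $L$, so locally it is a finite sum $\sum_\gamma b_\gamma(y)\partial_z^\gamma\delta_0(z)$. Its value on a test function $\phi(y)z^\gamma\psi(z/t)$ is at most $Ct^{|\gamma|-1}\|\nabla v\|_{L^2(\{|z|<2t\})}$. This tends to zero if $|\gamma|\ge1$. Thus $\Delta^2v=-8\pi^2b(y)\delta_0(z)$ for some distribution $b$.

Suppose first that $b$ is smooth, and let $v_0=b(y)\log|z|$. Since $\Delta_z^2\log|z|=-8\pi^2\delta_0$,
\[
\Delta^2(v-v_0)=-2\Delta_z(\Delta b\,\log|z|)-\Delta^2b\,\log|z|\in W^{-2,2}_{loc}.
\]
So $v-v_0\in W^{2,2}_{loc}$, and Hardy's inequality in $z$ gives $\|v-v_0\|_t\to0$ as $t\to0$. Since $\|v_0\|_t$ is bounded, $J_1(v)=\lim_{t\to0}J_t(v_0)$.

In this limit the set $\{|z|\le t\}$ contributes nothing, by \eqref{core}. On $\{t<|z|<2t\}$, each derivative in $y$ gains a factor $O(t|\log t|)$ over a derivative in $z$. Hence
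\[
J_1(v)=\int\varphi|b|^2\,dy\cdot\int_{\R^4}I(\log|z|,\psi z)\,dz .
\]
For $\log|z|$ on $\R^4$ we have $P_{\alpha\beta}=|z|^{-4}\delta_{\alpha\beta}$, so the first two terms of $I$ cancel. The field $\psi z$ is a gradient. With $F(|z|)=\dv(\psi z)$, the remaining term is therefore $|z|^{-2}F''(|z|)$, and its integral is $2\pi^2F(0)=8\pi^2$. So $J_1(v)=8\pi^2\int\varphi|b|^2$.

In general, mollify $v$ in $y$. The mollifications satisfy the hypotheses on a slightly smaller cylinder and converge in $\|\cdot\|_1$. Thus $J_1(v)=\lim_{s\to0}8\pi^2\int\varphi|b_s|^2$, where $b_s$ are the mollifications of $b$. Both claims follow.
\end{proof}

\begin{lem}[Blow-up Lemma]\label{blowup}
Let $f_i$ be stationary on $Q_5$, with $\mu_i=\mu_{f_i}$ of bounded mass. Suppose that $0<\eps_i\to0$ and
\[
\int_{Q_5}\big(|z|^2|\nabla^2f_i|^2+|\nabla f_i|^2\big)\le\eps_i^2 .
\]
Then
\begin{equation}\label{cacc}
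\int_{Q_4}|\nabla\nabla_yf_i|^2\le C\eps_i^2,
\end{equation}
and along a subsequence $\mu_i\rightharpoonup\Theta\,dy$ in $Q_4$ for a constant $\Theta\ge0$.

If $\Theta>0$, then along a further subsequence there are a map $v$ with $\int_{Q_4}|\nabla v|^2\le1$, a harmonic function $g:B^n_4\to\R^4$ with $\Theta\int|g|^2\le1$, and nonnegative measures $A,D$ on $B_4^n$ with the following properties.
\begin{enumerate}
\item Whenever continuous maps $T_i:B^n_4\to\R^4$ converge locally uniformly to $T$,
\begin{align*}
\eps_i^{-2}|z-\eps_iT_i(y)|^2\mu_i&\rightharpoonup|z|^2|\nabla^2v|^2dx+A+\Theta|g-T|^2dy,\\
\eps_i^{-2}|\nabla f_i|^2dx&\rightharpoonup|\nabla v|^2dx+D .
\end{align*}
\item $7D\le A$, and $V:=\frac12A-3D\ge\frac1{14}A$ is a subharmonic function.
\item If $V=0$ on $B_2^n$, then $\Delta^2v=0$ in $Q_2$.
\end{enumerate}
\end{lem}

\begin{proof}
We suppress the index $i$ on $P$ and $G$. For a fixed test field, the terms of \eqref{stress} that contain $G$ or a derivative of $\psi$ are $O(\eps_i^2)$.

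\emph{Step 1: the limit measure.} For $\varphi\in C_c^\infty(B_5^n)$, the field $\varphi^2\psi z_\alpha e_\alpha$ gives
\[
4\int\varphi^2\psi|\nabla\nabla_yf_i|^2\le8\int\psi|\varphi||\nabla\varphi||\nabla\nabla_yf_i|\,|z||\nabla^2f_i|+C\eps_i^2 .
\]
This proves \eqref{cacc}, so $P_{aj}\to0$ in $L^1(Q_4)$ for every $j$. Any limit of $\mu_i$ is supported on $L$, and the fields $\varphi\psi e_a$ show that it is $\Theta\,dy$ with $\Theta$ constant. The fields $\varphi\psi z_\beta e_\alpha$ then give
\[
P_{\alpha\beta}\,dx\rightharpoonup\tfrac14\Theta\,\delta_{\alpha\beta}\,dy .
\]

Let $v_i$ be $f_i/\eps_i$ minus its mean over $Q_5$. A subsequence converges weakly in $W^{1,2}$ to some $v$. By \eqref{linear} the convergence is smooth away from $L$, and by \eqref{EL} we have $\Delta^2v=0$ there. By \eqref{cacc}, $\nabla_yv_i\to\nabla_yv$ strongly in $L^2(Q_4)$. In particular, $v$ satisfies the hypotheses of Lemma \ref{neck}.

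\emph{Step 2: the center of mass.} The measures $\eps_i^{-1}z_\alpha\mu_i$ and $\eps_i^{-1}P_{a\alpha}dx$ are bounded on $Q_4$ by the Cauchy--Schwarz inequality, and they tend to zero away from $L$. Call their limits $\Theta g_\alpha$ and $p_{a\alpha}$. Test \eqref{stress} with $\varphi\psi e_\alpha$ and with $\varphi\psi z_\alpha e_a$, divide by $\eps_i$, and use \eqref{cacc}. In the sense of distributions we get
\[
\partial_ap_{a\alpha}=0,\qquad4p_{a\alpha}=-\Theta\,\partial_ag_\alpha .
\]
Hence $g$ is a harmonic function.

\emph{Step 3: second moments.} Define $A+\Theta|g|^2dy$, $D$ and $\tau$ as the restrictions to $L$ of the limits of $\eps_i^{-2}|z|^2\mu_i$, $|\nabla v_i|^2dx$ and $|\nabla\nabla_yv_i|^2dx$, respectively. Expanding the square proves (1). The choice $T_i=g$ shows that $A\ge0$, and therefore $\Theta\int|g|^2\le1$. Similarly, the restriction to $L$ of the limit of
\[
\eps_i^{-2}\sum_a\big|\nabla\partial_af_i+\eps_i\,\partial_ag_\alpha\nabla\partial_\alpha f_i\big|^2dx
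\]
is $\tau-\frac12\Theta|\nabla g|^2dy+\frac14\Theta|\nabla g|^2dy$. Thus
\begin{equation}\label{tilt}
4\tau\ge\Theta|\nabla g|^2dy=\tfrac12\Theta\,\Delta|g|^2dy .
\end{equation}

\emph{Step 4: positivity of $V$.} For compactly supported $w\in W^{2,2}(\R^4)$, integration by parts gives
\[
\int|z|^2|\nabla^2w|^2=\int|z|^2|\Delta w|^2+6\int|\nabla w|^2,\qquad\int|\nabla w|^2=\int\Delta w\cdot(z\cdot\nabla w).
\]
The second identity implies $\int|\nabla w|^2\le\int|z|^2|\Delta w|^2$. After a translation we conclude that
\[
7\int|\nabla w|^2\le\int|z-z_0|^2|\nabla^2w|^2\qquad\text{for every }z_0\in\R^4 .
\]
Apply this on almost every slice, with $z_0=\eps_ig(y)$ and $w=\psi(z/t)(v_i(y,z)-c_i(y))$. Here $c_i(y)$ is the mean of $v_i(y,\cdot)$ over $\{t<|z|<2t\}$. When $\eps_i|g(y)|\le t$, the Poincar\'e inequality on this annulus gives
\[
7\int_{|z|<t}|\nabla_zv_i|^2\le\int_{|z|<t}|z-\eps_ig|^2|\nabla^2v_i|^2+C\int_{t<|z|<2t}\big(t^2|\nabla^2v_i|^2+|\nabla v_i|^2\big).
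\]
Integrate against a test function $\varphi(y)\ge0$, let $i\to\infty$, and then let $t\to0$. Since $\nabla_yv_i$ converges strongly, we obtain $7D\le A$.

\emph{Step 5: subharmonicity.} We pass to the limit in $\int I(v_i,\xi_1)=0$. The error term in \eqref{core} does not concentrate on $L$, by \eqref{cacc} and the strong convergence of $\nabla_yv_i$. Therefore
\[
\int_{Q_4\setminus L}I(v,\xi_1)+4\int\varphi\,d\tau=\int\Delta\varphi\,dV+\frac\Theta2\int|g|^2\Delta\varphi\,dy .
\]
For $\varphi\ge0$, \eqref{tilt} gives $\int\Delta\varphi\,dV\ge\int_{Q_4\setminus L}I(v,\xi_1)$. Lemma \ref{neck} now yields the rest of (2), and (3).
\end{proof}

Since $H_f$ is bounded, it suffices to prove Theorem \ref{carleson} for $0<p\le1$. Fix such a $p$ and set
\[
h_f(x,r)=\mathbf 1_{\Bad_r(f)}(x)\,H_f(x,r)^p .
\]

\begin{lem}[Decay or Growth]\label{alt}
There is $C_0=C_0(m)$ with the following property. For $0<\sigma\le1/10$ and $\kappa>0$ there is $\delta=\delta(m,N,\Lambda_0,p,\sigma,\kappa)>0$ such that, if $f$ is stationary on a domain containing $B_{20}$ and
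\[
\theta(0,10)\le\Lambda_0,\qquad r_f(0)\le\sigma,\qquad H_f(0,10)\le\delta,
\]
then
\[
H_f(0,\sigma)^p\le C_0\sigma^{2p}H_f(0,10)^p+\kappa\sum_{j\ge1}2^{(4-p)j}\int_{B_3}h_f(x,2^{-j})\,dx .
\]
\end{lem}

\begin{proof}
Suppose that the inequality fails for maps $f_i$ with $H_{f_i}(0,10)\to0$. Put $\eps_i^2=2\cdot10^{n+2}H_{f_i}(0,10)$, which is positive since $f_i$ is not constant on $B_{10}$. Choose planes $L_i$ for which the integral over $B_{10}$ in the definition of the excess is at most $\eps_i^2$.

For large $i$ we have $\dist(0,L_i)\le2\sigma$, since otherwise \eqref{linear} would give $r_{f_i}(0)>\sigma$. After a rigid motion, $L_i=L$ and the original center is a point $x_i$ with $|x_i|\le2\sigma$. Lemma \ref{blowup} applies. By \eqref{linear} and $r_{f_i}(x_i)\le\sigma$, we have $\Theta>0$.

Fix $s=2^{-j}$ and $x=(y,z)$ with $|y|<2$ and $|z|<s/4$. Then $B_s(x)\supset B^n_{s/2}(y)\times B^4_{s/2}$. Since $\mu_i$ concentrates in this set, $x\in\Bad_s(f_i)$ for large $i$. We claim that
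\begin{equation}\label{lower}
\liminf_{i\to\infty}\eps_i^{-2}H_{f_i}(x,s)\ge s^{-n-2}A(B^n_{s/2}(y))\ge c(m)s^{-2}V(y).
\end{equation}
Pass to a subsequence realizing the lower limit, and let $L_i'$ realize $H_{f_i}(x,s)$ up to $o(\eps_i^2)$. Then
\[
\int_{B_s(x)}\dist(\cdot,L_i')^2d\mu_i\le C\eps_i^2,\qquad \mu_i\rightharpoonup\Theta\,dy .
\]
So $L_i'\to L$, and $L_i'$ is the graph of an affine map $\eps_iT_i$ that tends to zero. The distance to $L_i'$ is $(1+o(1))|z-\eps_iT_i(y)|$. By the triangle inequality, $\int_{B_s(x)}|T_i|^2d\mu_i$ is bounded. As $\Theta>0$, the coefficients of $T_i$ are bounded, and a subsequence converges. The first inequality in \eqref{lower} now follows from Lemma \ref{blowup}(1). The second follows from $A\ge2V$ and the mean value inequality.

Because the asserted inequality fails,
\[
\kappa\,s^{p-4}\int_{B_3(x_i)}h_{f_i}(x,s)\,dx\le H_{f_i}(x_i,\sigma)^p\le(\sigma^{-n-2}\eps_i^2)^p .
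\]
Fatou's lemma and \eqref{lower} give $s^{-p}\int_{B^n_2}V^p\le C$, with $C$ independent of $s$. Letting $j\to\infty$, we find $V=0$ on $B^n_2$.

It follows that $A=D=0$ on $B_2^n$ and that $v$ is biharmonic in $Q_2$. Hence $|\nabla v|+|\nabla^2v|\le C(m)$ on $Q_1$. If $T$ is the affine Taylor polynomial of the harmonic function $g$ at $0$, then $\Theta|g-T|^2\le C(m)\sigma^4$ on $B^n_{3\sigma}$. Using the graph of $\eps_iT$ as a competitor, Lemma \ref{blowup}(1) gives
\[
\limsup_{i\to\infty}\eps_i^{-2}H_{f_i}(x_i,\sigma)\le C(m)\,\sigma^{-n-2}\sigma^{n+4}=C(m)\sigma^2 .
\]
This is a contradiction if $C_0(m)$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{carleson}]
Choose a cutoff $0\le\chi\le1$ that equals $1$ on $B_1$ and is supported in $B_{3/2}$. Put
\[
F(r)=r^{-4}\int\chi(x)h_f(x,r)\,dx .
\]
By \eqref{morrey} and \eqref{volume}, both $F(r)$ and $r^{-4}\int_{B_2}h_f(x,r)\,dx$ are bounded for $r\le1$. The constants $\sigma$ and $\kappa$ are chosen below. Let $\delta$ be given by Lemma \ref{alt}, and let $R,\eta$ be given by Lemma \ref{rigid}. We consider $r\le r_0:=1/(100R)$.

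Let $Z(r)$ be $r^{-4}$ times the volume of the set of $x\in B_{3/2}\cap\Bad_r(f)$ with $H_f(x,10r)>\delta$. By Lemma \ref{rigid}, each such $x$ satisfies
\[
\int_{B_{Kr}(x)}W(x',Rr)\,d\mu_f(x')>\eta r^n .
\]
Integrating in $x$ gives $Z(r)\le C\int_{B_2}W(x',Rr)\,d\mu_f(x')$. By \eqref{pinch},
\begin{equation}\label{packing}
\int_0^{r_0}Z(r)\frac{dr}r\le C .
\end{equation}

Now let $x\in B_{3/2}\cap\Bad_{\sigma r}(f)$. Every $x'\in B_r(x)$ lies in $\Bad_{11r}(f)$ and satisfies $H_f(x,10r)\le C(m)H_f(x',11r)$. The rescaled form of Lemma \ref{alt} therefore gives
\begin{align*}
h_f(x,\sigma r)\le{}&C(m)\sigma^{2p}r^{-m}\int_{B_r(x)}h_f(x',11r)\,dx'+\Lambda_0^p\,\mathbf 1_{\{H_f(x,10r)>\delta\}}\\
&+\kappa\sum_{j\ge1}2^{-pj}r^{-n}(2^{-j}r)^{-4}\int_{B_{3r}(x)}h_f(x',2^{-j}r)\,dx' .
\end{align*}
Multiply by $(\sigma r)^{-4}\chi(x)$ and integrate over $\Bad_{\sigma r}(f)$. By \eqref{volume},
\[
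(\sigma r)^{-4}\int_{\Bad_{\sigma r}(f)\cap B_{3r}(x')}\chi\le Cr^n\big(\chi(x')+r\mathbf 1_{B_2}(x')\big),
\]
with $C$ independent of $\sigma$. Fubini's theorem yields
\[
F(\sigma r)\le C_1\sigma^{2p}F(11r)+C_1\kappa\sum_{j\ge1}2^{-pj}F(2^{-j}r)+C\,(r+Z(r)),
\]
where $C_1$ does not depend on $\sigma$ or $\kappa$.

Choose $\sigma$ and $\kappa$ so that $C_1\sigma^{2p}\le\frac14$ and $C_1\kappa\sum_j2^{-pj}\le\frac14$. Integrate over $[t,r_0]$ against $dr/r$. Since $F$ is bounded, replacing $F(cr)$ by $F(r)$ changes such an integral by at most $C|\log c|$. As $\sum_jj2^{-pj}<\infty$, \eqref{packing} gives
\[
\int_t^{r_0}F(r)\frac{dr}r\le\frac12\int_t^{r_0}F(r)\frac{dr}r+C .
\]
Let $t\to0$. The range $r_0\le r\le1$ contributes a bounded amount.
\end{proof}

\section{Improved Regularity Results}

We now state the three results described in the introduction. Their proofs occupy the three subsections below.

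\begin{thm}\label{main}
Let $f:B_4\subset\R^m\to N$ be a stationary biharmonic map with $\int|\nabla^2f|^2\le\Lambda$. For every $k\ge1$ and $q>0$,
\begin{equation}\label{weighted}
\int_{B_1\setminus\Sing(f)}\big(r_f^k|\nabla^kf|\big)^q\,r_f^{-4}\le C(m,N,\Lambda,k,q).
\end{equation}
In particular,
\[
\int_{B_1\setminus\Sing(f)}|\nabla^kf|^{4/k}\le C(m,N,\Lambda,k)\qquad\text{for all }k\ge1 .
\]
Moreover, $f\in W^{4,1}(B_1)$ and $\|f\|_{W^{4,1}(B_1)}\le C(m,N,\Lambda)$.
\end{thm}

\begin{rem}\label{sharp}
Let
\[
\omega(\zeta)=\frac{(2\zeta,|\zeta|^2-1)}{1+|\zeta|^2},\qquad\varrho(\zeta)=\frac2{1+|\zeta|^2}\qquad(\zeta\in\R^4),
\]
and let $\mathcal P=\Delta_{\Sp^4}^2-2\Delta_{\Sp^4}$ be the Paneitz operator. Its conformal covariance reads
\begin{equation}\label{paneitz}
\Delta^2(w\circ\omega)=\varrho^4(\mathcal Pw)\circ\omega .
\end{equation}
Also, $\Delta^2(w(x/|x|))=|x|^{-4}(\mathcal Pw)(x/|x|)$ on $\R^5\setminus\{0\}$. So if $N$ violates Condition S, there is a nonconstant smooth $w:\Sp^4\to N$ such that $w\circ\omega$ is biharmonic with finite energy.

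The maps $f_\lambda(y,z)=w(\omega(z/\lambda))$ are then smooth and biharmonic, with bounded energy on $B_4$. They satisfy $\int_{B_1}|\nabla^kf_\lambda|^{p/k}\ge c\lambda^{4-p}$, so no uniform bound holds for $p>4$. They also satisfy $r_{f_\lambda}\le|z|+C\lambda$, so \eqref{weighted} fails for $q=0$. Thus Theorem \ref{main} cannot come from a bound on the regularity scale alone.
\end{rem}

For the next result, let $f_i:B_4\to N$ be stationary biharmonic maps with $f_i\rightharpoonup f$ in $W^{2,2}$ and $|\Delta f_i|^2dx\rightharpoonup|\Delta f|^2dx+\nu$. It is known that $\nu=\Theta\,\Hm^n|_\Sigma$, where $\Sigma$ is a closed $n$-rectifiable set of locally finite measure and $0<\Theta<\infty$ a.e.\ on $\Sigma$; see \cite{Scheven,HY} and \cite[Section 2.2]{GJXZ}.

\begin{thm}[Energy Identity]\label{identity}
For $\Hm^n$-a.e.\ $x\in\Sigma$ there are finitely many nonconstant smooth biharmonic maps $\omega_1,\dots,\omega_J:\R^4\to N$ such that
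\[
\Theta(x)=\sum_{j=1}^J\int_{\R^4}|\Delta\omega_j|^2 .
\]
Each $\omega_j$, extended constantly along the tangent plane of $\Sigma$ at $x$, is a weak limit of rescalings of a subsequence of the $f_i$ about points converging to $x$.
\end{thm}

\begin{thm}\label{example}
There is a smooth closed submanifold $N\subset\R^{12}$, diffeomorphic to $\Sp^4\times\Sp^5$, with the following property. For every $m\ge5$ there is a stationary biharmonic map $f\in W^{2,2}(B_4,N)$ such that $\dim\Sing(f)=m-4$ and
\[
\int_{B_r(x)\setminus\Sing(f)}|\nabla^kf|^{p/k}=\infty
\]
for all $x\in\Sing(f)$, all small $r>0$, all $k\ge1$ and all $p>4$.
\end{thm}

\subsection{Proof of the critical estimates}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reg}(1), the integrand in \eqref{weighted} is bounded where $r_f\ge1/2$. Suppose that $0<r_f(x)<1/2$. For $r_f(x)\le r\le2r_f(x)$, the same lemma gives $r_f(x)^k|\nabla^kf(x)|\le CH_f(x,r)^{1/2}$. So the integrand at $x$ is at most
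\[
C\int_{r_f(x)}^1H_f(x,r)^{q/2}\,\frac{dr}{r^5}.
\]
Now \eqref{weighted} follows from Theorem \ref{carleson} with $p=q/2$. The choice $q=4/k$ gives the second estimate.

The set $\Sing(f)$ is closed and $\Hm^{m-1}$-null, so almost every line parallel to a coordinate axis misses it. The classical derivatives of order at most four are integrable, and hence they are the distributional derivatives.
\end{proof}

\subsection{Proof of the energy identity}

\begin{proof}[Proof of Theorem \ref{identity}]
We have $|\nabla^2f_i|^2-|\Delta f_i|^2=\partial_{jl}(|\nabla f_i|^2\delta_{jl}-G_{jl})$, and $f_i\to f$ strongly in $W^{1,2}$. So $\nu$ is also the defect measure of $\mu_i=\mu_{f_i}$.

At $\Hm^n$-a.e.\ $x\in\Sigma$, the measure $\nu$ has an approximate tangent plane of multiplicity $\Theta(x)$, and $r^{-n}\int_{B_r(x)}(|\nabla^2f|^2+|\nabla f|^4)\to0$. We blow up at such a point and take a diagonal subsequence. We may then assume that the domains of the $f_i$ exhaust $\R^m$, that $\theta$ is uniformly bounded, that $\nabla f_i\to0$ in $L^2_{loc}$, and that $\mu_i\rightharpoonup\Theta\,dy$ with $\Theta=\Theta(x)>0$.

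By \eqref{linear}, all derivatives of $f_i$ tend to zero locally uniformly away from $L$. By \eqref{cacc}, $\nabla\nabla_yf_i\to0$ in $L^2(Q_4)$. Interpolation along lines parallel to $L$, using the boundedness of $N$, gives $\nabla_yf_i\to0$ in $L^4(Q_3)$.

\emph{Step 1: choice of a slice.} Let $e_i(y)=\int\psi|\nabla^2f_i|^2dz$. We claim that $e_i\to\Theta$ in measure on $B_1^n$. Test \eqref{stress} with $\varphi(y)\psi(z)e_a$. The terms that contain $G$ but no derivative of $\psi$ have the form $\psi G_{bc}\nabla^3\varphi$. In them we move two derivatives onto $G_{bc}$. By Theorem \ref{main}, $\nabla^3f_i$ is bounded in $L^{4/3}(Q_3)$, so
\[
|\nabla_y^2G_{bc}|\le C\big(|\nabla_y^2f_i|^2+|\nabla^3f_i||\nabla_yf_i|\big)\to0\quad\text{in }L^1(Q_3).
\]
The terms that contain a derivative of $\psi$ are supported away from $L$, where we may integrate by parts freely. Since also $P_{aj}\to0$ in $L^1$, we obtain $\nabla e_i=\dv F_i+F_i'$ with $F_i,F_i'\to0$ in $L^1(B^n_3)$.

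We conclude as in Allard's constancy lemma \cite{Allard}. For a cutoff $\chi\in C_c^\infty(B_3^n)$, the function $\chi e_i$ is the sum of $\Delta^{-1}\dv\dv(\chi F_i)$ and of $\Delta^{-1}\dv$ of a bounded sequence in $L^1$. The first part tends to zero in distributions, and also in measure by the weak $(1,1)$ estimate. The second is precompact in $L^1_{loc}$, so it converges to $\chi\Theta$. This proves the claim.

We now use the claim, the weak $(1,1)$ bound for the maximal function, the fact that $\Hm^n(\Sing(f_i))=0$, and \eqref{weighted} with $k=2$, $q=1$. They allow us to choose $y_i\in B^n_1$ such that $\rho_i(z):=r_{f_i}(y_i,z)$ is positive on $B_1^4$ and
\begin{gather}
\int_{B_1^4}|\nabla^2f_i|^2(y_i,z)\,dz\to\Theta,\qquad\int_{B_1^4}\rho_i^{-2}|\nabla^2f_i|(y_i,z)\,dz\le C,\label{slice}\\
\sup_{t\le1}t^{-n}\int_{B^n_t(y_i)\times B^4_2}|\nabla\nabla_yf_i|^2\to0 .\label{maximal}
\end{gather}

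\emph{Step 2: bubbles.} Call a sequence $z_i\in B_1^4$ a \emph{center} if
\[
\liminf_{i\to\infty}\rho_i(z_i)^2|\nabla^2f_i|(y_i,z_i)>0 .
\]
Then $z_i\to0$ and $\lambda_i:=\rho_i(z_i)\to0$. Along a subsequence, the maps $\tilde f_i=f_i((y_i,z_i)+\lambda_i\,\cdot)$ converge weakly in $W^{2,2}_{loc}$ and their energy measures converge to some $\tilde\mu$. We may also assume that $\lambda_i^{-1}\rho_i(z_i+\lambda_i\zeta)\to\tilde\rho(\zeta)$ locally uniformly.

By \eqref{maximal} and boundedness, the limit map is a function $\tilde\omega$ of $\zeta\in\R^4$ alone. By \eqref{stress} with $\xi=\varphi e_a$, we have $\tilde\mu=dy\times\mu'$, and $\mu'(\R^4)<\infty$ by the bound on $\theta$. Lemma \ref{reg}(2) shows that each point of $Z=\{\tilde\rho=0\}$ is an atom of $\mu'$ of definite mass. So $Z$ is finite.

Near $\{0\}\times(\R^4\setminus Z)$ the convergence is smooth. Hence $\tilde\omega$ is biharmonic away from $Z$, and it is nonconstant because $\tilde\rho(0)=1$ and $\nabla^2\tilde\omega(0)\ne0$. Logarithmic cutoffs show that $\tilde\omega$ is weakly biharmonic on $\R^4$, so it is smooth by \cite{Wang4}. Its energy $\int|\nabla^2\tilde\omega|^2=\int|\Delta\tilde\omega|^2$ is at least some $\eps_*(m,N)>0$. Otherwise Lemma \ref{reg}(2) would apply at all scales and make $\tilde\omega$ constant.

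\emph{Step 3: counting the energy.} Call two centers \emph{separated} if
\[
\lambda_i/\lambda_i'+\lambda_i'/\lambda_i+|z_i-z_i'|/\lambda_i\to\infty .
\]
In that case, for compact sets $\Gamma\subset\R^4\setminus Z$ and $\Gamma'\subset\R^4\setminus Z'$, the sets $z_i+\lambda_i\Gamma$ and $z_i'+\lambda_i'\Gamma'$ are eventually disjoint. Indeed, at a common point $\rho_i$ would be comparable to both $\lambda_i$ and $\lambda_i'$. By \eqref{slice}, the bubbles of pairwise separated centers therefore have total energy at most $\Theta$. After passing to a subsequence at most $\Theta/\eps_*$ times, we obtain a family of pairwise separated centers $z_i^j$ that cannot be enlarged along any further subsequence. Let $\lambda_i^j$, $Z_j$ and $\omega_j$ be the associated data.

Fix $t>0$ and let $E_i=\{z\in B_1^4:\rho_i^2|\nabla^2f_i|(y_i,z)\ge t\}$. There are compact sets $\Gamma_j\subset\R^4\setminus Z_j$ with $E_i\subset\bigcup_j(z_i^j+\lambda^j_i\Gamma_j)$ for large $i$. If not, a diagonal argument gives a center $z_i'$ that eventually avoids all such sets. Along a subsequence it is not separated from some $z_i^j$. Then $(z_i'-z_i^j)/\lambda_i^j$ subconverges to a point $\zeta$ with $\tilde\rho_j(\zeta)=\lim\lambda_i'/\lambda_i^j>0$, which is a contradiction.

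Outside $E_i$ we have $|\nabla^2f_i|^2\le t\rho_i^{-2}|\nabla^2f_i|$. So \eqref{slice} gives $\Theta\le\sum_j\int|\nabla^2\omega_j|^2+Ct$. Let $t\to0$.
\end{proof}

\subsection{Construction of the example}

Let $\omega$ and $\varrho$ be as in Remark \ref{sharp}. By \eqref{paneitz}, $\Delta^2\omega=24\varrho^4\omega$. Write $\Pi_u=\mathrm{Id}-u\otimes u$ for $u\in\Sp^4$, and let $O(4)$ act on the first factor of $\R^5=\R^4\times\R$. Let $\mathcal T^a$ be the Fr\'echet space of smooth equivariant maps $U:\R^4\to\R^5$ with $U\cdot\omega=0$ and $|\nabla^kU|\le C_k(1+|\zeta|)^{a-k}$ for all $k$. The linearized operator at $\omega$ is
\[
\mathcal JU=\Pi_\omega\Delta^2U-24\varrho^4U .
\]

\begin{lem}\label{inverse}
For $1<a<3$ and for $a>3$, the operator $\mathcal J:\mathcal T^a\to\mathcal T^{a-4}$ has a continuous linear right inverse. On each of these two ranges it is given by a formula independent of $a$.
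\end{lem}

\begin{proof}
Let $\vartheta=2\arctan|\zeta|$ and $s=\pi-\vartheta$. Regarded as a vector field on the punctured sphere, $U$ has the form $\phi(\vartheta)\partial_\vartheta=\nabla w$ with $\phi$ smooth and odd. The condition $U\in\mathcal T^a$ means $\phi^{(k)}=O(s^{-a-k})$ as $s\to0$. On $\Sp^4$, with position vector $x$, we have componentwise
\[
\Delta(\nabla w)=\nabla(\Delta w+2w)-2(\Delta w)x,\qquad\Delta(wx)=(\Delta w-4w)x+2\nabla w .
\]
Hence $\Pi_x\mathcal P(\nabla w)-24\nabla w=\nabla(\Delta^2-2\Delta-24)w$. By \eqref{paneitz},
\[
\mathcal J=\varrho^4(\mathcal D-4)(\mathcal D+6),\qquad\mathcal D\phi=-(\phi'+3\phi\cot\vartheta)' .
\]

Both factors have regular singular points at $0$ and $\pi$, with exponents $1$ and $-3$. For $c\in\{-4,6\}$ and smooth odd $g$, let $T_cg$ be the smooth odd solution of $(\mathcal D+c)\phi=g$ with $\phi'(0)=0$. If $g=O(s^{-b})$, variation of constants gives
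\[
T_cg=O(s^{2-b})\quad(b>5),\qquad T_cg=\gamma(g)s^{-3}+O(s^{2-b})\quad(3<b<5),
\]
with $\gamma$ linear. These bounds hold with derivatives and are continuous in $g$.

For $g\in\mathcal T^{a-4}$ we have $\varrho^{-4}g=O(s^{-a-4})$. So $T_6T_{-4}\varrho^{-4}$ is the required inverse when $a>3$. When $1<a<3$, it has to be corrected by an element of the kernel that removes the term in $s^{-3}$. A nonzero smooth odd solution of $(\mathcal D+6)\phi_*=0$ satisfies $\phi_*=\gamma_*s^{-3}+O(s^{-1})$. Here $\gamma_*\ne0$: otherwise $\phi_*$ would be regular at both poles, whereas $\mathcal D\ge0$ on $L^2(\sin^3\vartheta\,d\vartheta)$. We subtract the appropriate multiple of $\phi_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
It suffices to treat $m=5$, since adding variables on which $f$ does not depend preserves stationarity. Let $E\subset[-1,1]$ be a compact null set that contains $0$ and has Hausdorff dimension one in every neighborhood of $0$. Let $d$ be a regularized distance to $E$, so that $d$ is smooth off $E$, comparable to $\dist(\cdot,E)$, and satisfies $|d^{(j)}|\le C_jd^{1-j}$. Put
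\[
\lambda(y)=e^{-1/d(y)},\qquad\rho=(\lambda^2+|z|^2)^{1/2},\qquad u_0(y,z)=\omega(z/\lambda(y)).
\]
Every derivative of $\log\lambda$ is $O(\lambda^{-\eps})$ for every $\eps>0$.

\emph{Step 1: a sphere-valued map with smooth error.} Let $\Cl^a$ be the space of smooth functions $w$ on $\{|y|<1,\ y\notin E,\ |z|<2\}$ such that
\[
|\partial_y^j\nabla_z^kw|\le C_{j,k,\eps}\,\lambda^{1-\eps}\rho^{a-k}\qquad\text{for all }j,k\ge0\text{ and }\eps>0 .
\]
These spaces decrease as $a$ increases. The operator $\partial_y$ preserves $\Cl^a$, the operator $\nabla_z$ maps it to $\Cl^{a-1}$, and $\Cl^a\cdot\Cl^b\subset\Cl^{a+b+1}$ because $\lambda\le\rho$. Moreover $u_0-(0,1)\in\Cl^{-1}$, so multiplication by $u_0$ preserves each space.

Call $U$ \emph{admissible} if it is $\R^5$-valued, equivariant in $z$, and orthogonal to $u_0$. For admissible $U\in\Cl^1$ set
\[
u[U]=\frac{u_0+U}{\sqrt{1+|U|^2}},\qquad\Err(U)=\Pi_{u[U]}\Delta^2u[U].
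\]
Since $\Delta_z^2u_0$ is parallel to $u_0$, we have $\Err(0)\in\Cl^{-3}$. Since $\Err(U)\cdot(u_0+U)=0$, the error $\Err(U)$ belongs to $\Cl^a$ as soon as $\Pi_{u_0}\Err(U)$ does.

Let $U'\in\Cl^b$ be admissible, with $b\ge1$, and write $u=u[U]$ and $u'=u[U+U']$. The product rule for the spaces $\Cl^a$ gives
\begin{gather*}
u-u_0\in\Cl^1,\qquad u'-u-U'\in\Cl^{b+2},\\
\Delta^2u-\Delta_z^2u_0\in\Cl^{-3},\qquad\Delta^2U'-\Delta_z^2U'\in\Cl^{b-2}.
\end{gather*}
Insert these relations in $\Err(U+U')-\Err(U)=\Pi_{u'}\Delta^2(u'-u)+(\Pi_{u'}-\Pi_u)\Delta^2u$. The result is
\begin{equation}\label{newton}
\Err(U+U')-\Err(U)-\mathcal J_\lambda U'\in\Cl^{b-2},
\end{equation}
where $\mathcal J_\lambda U'=\Pi_{u_0}\Delta_z^2U'-24\lambda^{-4}\varrho(z/\lambda)^4U'$.

Next let $b\ge1$ be an odd integer and let $Y\in\Cl^{b-4}$ be admissible. We claim that $\mathcal J_\lambda U'=\psi Y$ has an admissible solution $U'\in\Cl^b$. Differentiation in $y$ at fixed $\zeta=z/\lambda$ is the operator $\partial_y+(\log\lambda)'z\cdot\nabla_z$, which preserves $\Cl^{b-4}$. So $\lambda^4(\psi Y)(y,\lambda\zeta)$ and all its $y$-derivatives have seminorms $O(\lambda^{b+1-\eps})$ in $\mathcal T^{b-4+\eps}$, for $0<\eps<1$. Apply Lemma \ref{inverse} for each $y$ and return to the variable $z$. The solution satisfies
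\[
|U'|\le C\lambda^{b+1-\eps}(\rho/\lambda)^{b+\eps}\le C\lambda^{1-2\eps}\rho^b,
\]
with the corresponding bounds on derivatives. This proves the claim.

Set $U_0=0$. Given $U_k$ with $\Err(U_k)\in\Cl^{2k-3}$, apply the claim with $b=2k+1$ and $Y=-\Pi_{u_0}\Err(U_k)$. Call the solution $U_k'$, and let $U_{k+1}=U_k+U_k'$. The field $(1-\psi)Y$ lies in every $\Cl^a$. So \eqref{newton} gives $\Err(U_{k+1})\in\Cl^{2k-1}$.

We sum the corrections as in Borel's lemma. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. As $t\to0$, $\chi(\rho/t)U_k'\to0$ in every seminorm of $\Cl^{2k}$, while $(1-\chi(\rho/t))U_k'$ lies in every $\Cl^a$. If $t_k\to0$ fast enough, then $U=\sum_k\chi(\rho/t_k)U_k'$ satisfies $U-U_k\in\Cl^{2k+1}$ for all $k$. By \eqref{newton},
\[
e:=\Err(U)\in\bigcap_a\Cl^a .
\]

Let $u=u[U]$ and $F_j=e\cdot\partial_ju$. All derivatives of $e$ and $F$ are $O(\lambda^{1/2})$, so both extend smoothly by zero across $\{y\in E\}$. Likewise, $u$ extends by the value $(0,1)$ to a map that is smooth off $S=E\times\{0\}$. Off $S$ we have $\Pi_u\Delta^2u=e$ and $e\cdot u=0$.

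\emph{Step 2: the target.} Let $\beta(x)=|x|^4/280$, so that $\Delta^2\beta=1$ on $\R^5$. On a small ball $B_\delta\subset\R^5$ there is a smooth diffeomorphism $w$ onto an open subset of $\R^5$ such that
\begin{equation}\label{wsystem}
\partial_jw\cdot\Delta^2w=-F_j-\partial_j\beta\qquad(1\le j\le5).
\end{equation}
Indeed, with $w(x)=x+\delta\tilde w(x/\delta)$ the system becomes
\[
\Delta^2\tilde w=-\delta^3\big((\mathrm{Id}+\nabla\tilde w)^T\big)^{-1}(F+\nabla\beta)(\delta\,\cdot)\quad\text{in }B_1 .
\]
For small $\delta$, the contraction principle gives a small solution in $C^{4,1/2}$ with zero Dirichlet data, and this solution is smooth in the interior.

Define
\[
\Phi(v,x)=\big(v,\ w(x),\ \beta(x)-e(x)\cdot v\big)\qquad(v\in\Sp^4,\ x\in B_\delta).
\]
The image of $\Phi$ is the graph of a smooth function over $\Sp^4\times w(B_\delta)$. Regard $w(B_\delta)$ as a flat piece of a smoothly embedded $5$-sphere $M\subset\R^6$. Cut the function off outside $\Sp^4\times w(B_{\delta/2})$, and let $N\subset\R^{12}$ be its graph over $\Sp^4\times M$.

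On $B_{\delta/2}$ put $f=\Phi(u(x),x)=(u,w,\beta)$. Off $S$ we have $\Delta^2f=(\Delta^2u,\Delta^2w,1)$. The space $T_fN$ is spanned by the vectors $(V,0,-e\cdot V)$ with $V\perp u$, and the vectors $(0,\partial_jw,\partial_j\beta-\partial_je\cdot u)$. The former are orthogonal to $\Delta^2f$ because $\Pi_u\Delta^2u=e$. The latter are orthogonal to it by \eqref{wsystem}, since $\partial_je\cdot u=-F_j$. So $f$ is biharmonic off $S$.

\emph{Step 3: stationarity.} Regard $\nabla_z^2u_0$ as a block of the full Hessian. Both $\nabla u$ and $\nabla^2u-\nabla_z^2u_0$ belong to $\Cl^{-2}$. Hence, for $y\notin E$,
\begin{equation}\label{sliceest}
\int_{|z|<2}\big(|\nabla u|^2+|\nabla^2u-\nabla_z^2u_0|^2\big)\,dz\le C\lambda .
\end{equation}
The measure $|\nabla_z^2u_0|^2dz$ on $\R^4$ has a fixed mass $E_0$ and first moment $O(\lambda)$. Since $\Hm^4(S)=0$, it follows that $f\in W^{2,2}\cap W^{1,4}$. Logarithmic cutoffs in $z$ vanish near the axis and tend to $1$ boundedly in $W^{2,2}\cap W^{1,4}$. They show that $f$ is weakly biharmonic across $S$.

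Let $\xi$ be a test field and put $\eta_k(y)=1-\chi(kd(y))$. By \eqref{smoothstress}, $\int I(f,\eta_k\xi)=0$. Since $E$ is null, $\eta_k\to1$ almost everywhere. By \eqref{smoothstress} again, the contribution of the smooth components $(w,\beta)$ converges to $\int I((w,\beta),\xi)$.

For the component $u$, let $\xi_y$ denote the first component of $\xi$. We have $|\eta_k^{(j)}|\le Cd^{-j}$, and these derivatives are supported in $\{d\le C/k\}$. So \eqref{sliceest} gives
\[
\int I(u,\eta_k\xi)=\int\eta_kI(u,\xi)+E_0\int\eta_k'(y)\,\xi_y(y,0)\,dy+O\Big(\int_{d\le C/k}\lambda^{1/2}d^{-3}dy\Big).
\]
The last term tends to zero. The middle term equals $-E_0\int\eta_k\,\partial_y\xi_y(y,0)\,dy$, which tends to $-E_0\int\partial_y\xi_y(y,0)\,dy=0$. Thus \eqref{stress} holds, and $f$ is stationary.

\emph{Step 4: the singularities.} On $\{|z|<\lambda\}$ we have
\[
\lambda^k\nabla_z^ku=(\nabla^k\omega)(z/\lambda)+o(1)\qquad\text{as }\lambda\to0 .
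\]
For $y_0\in E$ and $p>4$, the integral of $|\nabla^kf|^{p/k}$ near $(y_0,0)$ is therefore bounded below by a multiple of the integral of $\lambda^{4-p}$ near $y_0$. That integral diverges, because $\lambda\le e^{-c/|y-y_0|}$. In particular, $\Sing(f)=S\cap B_{\delta/2}$, which has dimension one. Rescaling the domain completes the proof.
\end{proof}

\end{document}
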